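\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H^{n-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\allowdisplaybreaks

\begin{document}

\title[The Bernstein problem for the quadratic Hessian equation]
{The Bernstein problem for the quadratic Hessian equation: the critical dimension is eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

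\begin{abstract}
We prove that, for $n\leq7$, an entire $2$-convex solution of $\s_2(D^2u)=1$ or of $\frac{\s_2}{\s_1}(D^2u)=1$ in $\R^n$ which lies above a quadratic polynomial is itself a quadratic polynomial. This fails for every $n\geq8$: we construct positive nonquadratic solutions of $\s_2(D^2u)=1$ that stay bounded on the Simons cone. We also prove, for all $2\leq k\leq n$, that entire $k$-convex solutions of $\s_k(D^2u)=1$ which grow at least quadratically are quadratic polynomials.
\end{abstract}

\maketitle
\tableofcontents

Keywords: quadratic Hessian equation, Hessian quotient equations, Liouville theorem, stable minimal hypersurfaces, Simons cone

2020 Mathematics Subject Classification: Primary: 35B53; Secondary: 35B08, 35J60, 53A10.

\section{Introduction}

We consider entire solutions of the quadratic Hessian equation
\begin{equation}\label{eq.s2}
\s_2(D^2u)=1\quad\text{in }\R^n
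\end{equation}
and of the Hessian quotient equation
\begin{equation}\label{eq.quot}
\frac{\s_2(D^2u)}{\s_1(D^2u)}=1\quad\text{in }\R^n.
\end{equation}
For a symmetric matrix $M$, $\s_k(M)$ is the $k$-th elementary symmetric polynomial in its eigenvalues, and $\Gamma_k$ is the cone on which $\s_1,\dots,\s_k$ are positive. We call $u$ \emph{$k$-convex} when $D^2u\in\Gamma_k$ everywhere.

By the interior Hessian estimates of Li--Wu \cite{LW26a,LW26b}, an entire solution trapped between two quadratic polynomials is quadratic. For the Laplace and Monge--Amp\`ere equations the lower bound alone is enough. For \eqref{eq.s2} and \eqref{eq.quot} we show that this depends on the dimension.

\begin{theorem}\label{thm.main}
Let $2\leq n\leq7$, and let $u\in C^\infty(\R^n)$ be a $2$-convex solution of \eqref{eq.s2} or \eqref{eq.quot}. If
\begin{equation}\label{eq.lower}
u(x)\geq-C_0(1+|x|^2)\quad\text{in }\R^n
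\end{equation}
for some constant $C_0$, then $u$ is a quadratic polynomial.
\end{theorem}

\begin{theorem}\label{thm.example}
Write $x=(x',x'')\in\R^4\times\R^4$ and $P(x):=|x|^{52}(|x'|^2-|x''|^2)^{38}$. Equation \eqref{eq.s2} has a smooth $2$-convex solution in $\R^8$ such that
\[
C^{-1}(1+P)\leq u\leq C(1+P).
\]
Consequently, Theorem \ref{thm.main} fails for both equations in every dimension $n\geq8$.
\end{theorem}

If the lower bound is a positive definite quadratic, the restriction on the dimension disappears, for every $k$-Hessian equation.

\begin{theorem}\label{thm.k}
Let $2\leq k\leq n$, and let $u\in C^\infty(\R^n)$ be a $k$-convex solution of $\s_k(D^2u)=1$. If $u(x)\geq c|x|^2-C$ in $\R^n$ for some $c,C>0$, then $u$ is a quadratic polynomial.
\end{theorem}

\begin{remark}\label{rem.shift}
As observed in \cite{LS26}, $u$ is a $2$-convex solution of \eqref{eq.quot} exactly when $u-\frac{|x|^2}{2(n-1)}$ is a $2$-convex solution of $\s_2=\frac{n}{2(n-1)}$. So it is enough to treat \eqref{eq.s2}. Together with Theorem \ref{thm.example}, this shift also shows that the analogue of Theorem \ref{thm.k} for \eqref{eq.quot} is false when $n\geq8$.
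\end{remark}

\begin{remark}
Semiconvex functions satisfy \eqref{eq.lower}. Thus, for $n\leq7$, Theorem \ref{thm.main} replaces the lower Hessian bound in the theorem of Shankar--Yuan \cite{SY22} by a lower bound on the solution. Some hypothesis is needed for all $n\geq3$, because of Warren's nonpolynomial solutions \cite{W16}.
\end{remark}

Interior estimates and rigidity theorems for Hessian equations have developed together.

For \eqref{eq.s2}, the interior Hessian estimate is due to Heinz \cite{H59} for $n=2$, Warren--Yuan \cite{WY09} for $n=3$, Shankar--Yuan \cite{SY25} for $n=4$, and Li--Wu \cite{LW26a} for all $n$. Another proof is given in \cite{HLT26}. Qiu--Yan \cite{QY26b} and Li--Wu \cite{LW26b} extended the estimate to $\s_k/\s_\ell=1$ with $k-\ell\in\{1,2\}$. All these estimates require a two-sided bound on $u$.

Without growth conditions, rigidity has been proved under assumptions on the Hessian. After the J\"orgens--Calabi--Pogorelov theorem, Chang--Yuan \cite{CY10} treated almost convex solutions of \eqref{eq.s2}, and Shankar--Yuan \cite{SY22} treated semiconvex ones. Recently Zhou--Zhu \cite{ZZ26} treated convex solutions of $\s_k=1$, and Qiu--Yan--Zhou--Zhu \cite{QYZZ26} treated semiconvex solutions of the quotient equations above. The conclusion of Theorem \ref{thm.k} was known for convex solutions \cite{BCGJ03}, under weaker convexity conditions \cite{LRW16,CX19}, under an additional quadratic upper bound \cite{WB22}, and for $2k>n$ \cite{Wan26}. See the table in \cite{ZZ26} for further results. To our knowledge, the range $2k\leq n$ was open.

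\medskip

The dimension enters through minimal hypersurfaces. Their relevance to \eqref{eq.s2} was noticed by Mooney \cite{M25}, who showed that a solution cannot touch from below a harmonic function on a minimal hypersurface. The overall picture resembles that for minimizers of the Allen--Cahn energy \cite{Sav09,LWW17}, and we follow Savin in first proving flatness at infinity and then improving it. Here, however, no minimizing property and no upper bound are assumed. The proof of Theorem \ref{thm.main} has three steps.

First, we let $R\to\infty$ in $u_R(x)=R^{-2}u(Rx)$ and allow the limit to take the value $+\infty$. We show that the closure of the set where it is finite is a slab. The level sets of $u$ are mean convex, which gives a one-sided area-minimizing property as in White \cite{Wh00}. The supersolution property makes the distance to the finite set superharmonic, as in Caffarelli--C\'ordoba \cite{CC93}. Together these facts let us enclose the set by stable minimal hypersurfaces, which are flat by \cite{Sim68,SS81}. This is the only use of $n\leq7$.

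For a nonquadratic solution, the graph of $u_R$ then turns out to be a narrow valley along a hyperplane. The main difficulty is that thin, very high walls might cross the valley. In the second step we exclude them. A wall produces a mountain pass point for almost every small linear perturbation. By the area formula, these points carry a definite amount of the total mean curvature of the graph. But the floor of the valley already accounts for almost all of it. This leads to a Harnack inequality for components of superlevel sets (Proposition \ref{prop.Harnack}).

Third, we stretch the valley to unit width. The partial Legendre transform of the limit is harmonic, as for Donaldson's equation \cite{He12}, and so it is a quadratic polynomial. Then either the valley was narrower than assumed, or Savin's small perturbation theorem \cite{Sav07} forces $|D^2u(0)|$ to be arbitrarily large. Both are impossible.

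Theorem \ref{thm.example} is proved in Section \ref{sec.example} with explicit barriers, in the spirit of Bombieri--De Giorgi--Giusti \cite{BDG69}. Theorem \ref{thm.k} is proved in Section \ref{sec.k}, with a power of the distance to a level set as a barrier.

\section{Preliminaries}

We write $x=(y,x_n)\in\R^{n-1}\times\R$, and use $B'_r$ and $\Delta'$ for balls and the Laplacian in $\R^{n-1}$. With $|M|$ the Frobenius norm, $2\s_2(M)=(\tr M)^2-|M|^2$ and $\Gamma_2=\{\tr M>|M|\}$. The function $\s_k^{1/k}$ is concave on the convex cone $\Gamma_k$. Adding a matrix of $\overline{\Gamma_k}$, for instance a nonnegative one, preserves $\Gamma_k$ and does not decrease $\s_k$; see \cite{CNS85}. If $M'$ is the upper left $(n-1)\times(n-1)$ block of $M$, then
\begin{equation}\label{eq.block}
\s_2(M)=M_{nn}\tr M'-\sum_{i<n}M_{in}^2+\s_2(M').
\end{equation}
In particular, if $\tr M'>0$, then $M+Ae_n\otimes e_n$ lies in $\Gamma_2\cap\{\s_2>1\}$ for large $A$.

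We use two classes of smooth functions:
\[
\cS:=\{u:\ D^2u\in\Gamma_2,\ \s_2(D^2u)\leq1\},\qquad
\cP:=\{f:\ D^2f\leq(\Delta f)I\}.
\]
Thus $f\in\cP$ when every sum of $n-1$ eigenvalues of $D^2f$ is nonnegative. These are the $(n-1)$-plurisubharmonic functions of \cite{HL13}. The convex cone $\cP$ contains $\cS$ and the affine functions. It also contains $q(y)+Kx_n^2$ whenever $q$ is quadratic, $\Delta'q\geq0$ and $2K\geq|D^2q|$.

For $f\in\cP$, differentiation gives
\begin{equation}\label{eq.div}
\dv X_f\geq\frac{\Delta f}{(1+|Df|^2)^{3/2}}\geq0,
\qquad X_f:=\frac{Df}{\sqrt{1+|Df|^2}}.
\end{equation}
Let $h$ be a regular value of $f$, let $G$ be a union of components of $\{f>h\}$, and let $O$ be a ball or a cylinder. Integrating $\dv X_{\Lambda f}$ over $G\cap O$ and letting $\Lambda\to\infty$, we get
\begin{equation}\label{eq.area}
\cH(\partial G\cap O)\leq\cH(\overline G\cap\partial O).
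\end{equation}

\begin{lemma}\label{lem.volume}
If $f\in\cP$ in $B_r(x)$ and $f(x)>h$, then the component of $\{f>h\}\cap B_r(x)$ containing $x$ has volume at least $c_0(n)r^n$.
\end{lemma}

\begin{proof}
After increasing $h$ slightly, we may assume it is a regular value. Let $V(s)>0$ be the volume of the part of the component in $B_s(x)$. By \eqref{eq.area} and the isoperimetric inequality, $V^{1-1/n}\leq C(n)V'$ almost everywhere. Now integrate.
\end{proof}

\begin{lemma}\label{lem.det}
If $M\in\Gamma_2$ and $M\geq-I$, then $\det(I+M)\leq e^{\s_2(M)}(1+\tr M)$.
\end{lemma}

\begin{proof}
We may assume $M>-I$. The function $\phi(t):=t^{-2}(t-\log(1+t))=\int_0^1\frac{s\,ds}{1+st}$ is decreasing, and the eigenvalues $\lambda_i$ are less than $S:=\tr M$. Hence
\[
\log\det(I+M)=S-\sum_i\lambda_i^2\phi(\lambda_i)\leq S-(S^2-2\s_2)\phi(S)\leq\log(1+S)+\s_2.\qedhere
\]
\end{proof}

Our limits may take the value $+\infty$. Let $f_j$ be defined on balls exhausting the space and locally uniformly bounded below. We write $f_j\rightsquigarrow f$ if $\liminf f_j(x_j)\geq f(x)$ whenever $x_j\to x$, and $f_j(x_j)\to f(x)$ for some such sequence. This is De Giorgi's $\Gamma$-convergence, that is, local Hausdorff convergence of the epigraphs. It is metrizable, every such sequence has a convergent subsequence, and the limit is lower semicontinuous. If $\vp$ is continuous, a strict local minimum point of $f-\vp$ is a limit of local minimum points of $f_j-\vp$. We pass to subsequences without comment.

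\medskip

Three known results will be quoted. In the first, the higher derivatives and the last assertion come from the Evans--Krylov theorem.

\begin{lemma}[Interior estimate, \cite{LW26a}]\label{lem.LW}
A smooth $2$-convex solution of $\s_2(D^2u)=1$ in $B_2$ satisfies $\|u\|_{C^l(B_{1/4})}\leq C(n,l,\|u\|_{L^\infty(B_2)})$ for every $l$. An entire $2$-convex solution with bounded Hessian is quadratic.
\end{lemma}

\begin{lemma}[Small perturbations, \cite{Sav07}]\label{lem.Savin}
Let $F$ be a nondecreasing function of symmetric matrices with $F(0)=0$, which is $C^2$ and uniformly elliptic on $\{|M|\leq\ve\}$. For each $\eta>0$ there is $c>0$ such that $F(D^2w)=0$ and $|w|\leq c$ in $B_1$ imply $|D^2w(0)|\leq\eta$. The constant $c$ depends only on $n,\eta,\ve$ and on the ellipticity constants and $C^2$ norm of $F$ on $\{|M|\leq\ve\}$.
\end{lemma}

\begin{lemma}[Minimal hypersurfaces, \cite{Mag12,SS81}]\label{lem.SS}
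Let $3\leq n\leq7$.
\begin{enumerate}
\item Let $h$ be smooth. Sets $F$ minimizing $\operatorname{Per}(F)+\int_Fh$ in a fixed ball of $\R^n$ have smooth boundaries. Any sequence of them has a subsequence converging in $L^1_{\rm loc}$, with locally smooth convergence of the boundaries.
\item Let $\Sigma$ be a smooth properly embedded stable minimal hypersurface in $B_\rho\subset\R^n$ with $\cH(\Sigma)\leq A\rho^{n-1}$. Then its second fundamental form is bounded by $C(n,A)/\rho$ in $B_{\rho/2}$. Sequences of such hypersurfaces subconverge locally smoothly, with multiplicity, to another one.
\end{enumerate}
\end{lemma}

\section{Proof of the rigidity theorem}

For $n=2$, Theorem \ref{thm.main} follows from J\"orgens' theorem. In this section $3\leq n\leq7$.

\subsection{Limits of solutions bounded from below}

A \emph{slab} is a set $\{x:x\cdot e\in I\}$, where $|e|=1$ and $I$ is a closed interval. The interval may be unbounded or a single point.

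\begin{proposition}\label{prop.slab}
Let $u_j\in\cS$ and $u_j\rightsquigarrow u_*\not\equiv+\infty$. Then $Z:=\overline{\{u_*<\infty\}}$ is a slab, and the $u_j$ are locally uniformly bounded in $\inte Z$.
\end{proposition}

\begin{proof}
Put $E:=\R^n\setminus Z$ and $d:=\dist(\cdot,Z)$. Let $\Lambda_j\to\infty$ so slowly that $f_j:=u_j/\Lambda_j\to\infty$ locally uniformly in $E$. The limit of $f_j$ is then $0$ on $Z$ and $+\infty$ on $E$, and $\s_2(D^2f_j)\to0$.

\smallskip
\emph{Step 1. The interior of $Z$.}
Fix $K\geq1$ and a bounded set $A$. For $\xi\in A$, minimize $f_j(x)+\frac K2|x-\xi|^2$ over a large fixed ball, and let $T_j$ be the set of all minimum points. Uniformly in $\xi$, a minimum point $x$ satisfies
\[
d(x)\to0,\qquad f_j(x)\to0,\qquad |Df_j(x)|=K|x-\xi|\to Kd(\xi).
\]
Moreover $\xi=x+Df_j(x)/K$ and $D^2f_j(x)\geq-KI$. By Lemma \ref{lem.det}, the Jacobian of $x\mapsto\xi$ on $T_j$ is at most
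\begin{equation}\label{eq.Jac}
(1+o(1))(1+\Delta f_j/K).
\end{equation}

Let $A\subset Z$ be compact. Then $Df_j\to0$ on $T_j$, so \eqref{eq.div} gives $\int_{T_j}\Delta f_j\leq C$ for large $j$, with $C$ independent of $K$. The area formula yields $|A|\leq|T_j|+C/K+o(1)$. Since $|T_j\setminus A|\to0$ and $K$ is arbitrary, $f_j\to0$ locally in measure on $Z$.

By Lemma \ref{lem.volume}, this has two consequences. First, $|E\cap B_r(x)|\geq c_0r^n$ for $x\in\overline E$, so $|\partial Z|=0$. Second, $f_j\to0$ locally uniformly in $\inte Z$. As $\Lambda_j$ may tend to infinity arbitrarily slowly, the $u_j$ are locally uniformly bounded there. Since the $f_j$ are subharmonic, we also have $Df_j\to0$ in $L^2_{\rm loc}(\inte Z)$. From now on we may assume $E\neq\emptyset$.

\smallskip
\emph{Step 2. A minimizing property.}
Let $g(s):=(1+s^2)^{-3/2}$, so that $\int_0^\infty g=1$, and let $0\leq\psi\in C_c^1(\R^n)$. Take $A\subset E$ open and bounded. Now $T_j$ accumulates only on $\partial Z$, so $|T_j|\to0$. Apply the area formula with the weight $\psi\,g(|Df_j|)$. Writing $\pi(\xi)$ for the almost everywhere unique nearest point of $Z$, we get from \eqref{eq.Jac}, \eqref{eq.div} and Step 1 that
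\[
\int_AKg(Kd)\,\psi\circ\pi\leq\limsup_j\int\psi\dv X_{f_j}\leq\int_E|D\psi|.
\]
Hence the measures $Kg(Kd)1_E\,dx$ are locally bounded. They concentrate on $\partial Z$ as $K\to\infty$, and a subsequence converges to a measure $\mu$ with
\begin{equation}\label{eq.trace}
\int\psi\,d\mu\leq\int_E|D\psi|\qquad\text{for all }0\leq\psi\in C^1_c(\R^n).
\end{equation}

\smallskip
\emph{Step 3. The function $d$ is superharmonic in $E$.}
Suppose that a smooth $\vp$ touches $d$ from below at $x_0\in E$, with $\Delta\vp(x_0)>0$. Let $z\in Z$ be nearest to $x_0$, and put $\nu:=(x_0-z)/d(x_0)$. From $d\leq|\cdot-z|$ we get $D\vp(x_0)=\nu$ and $\vp_{\nu\nu}(x_0)\leq0$. So $D^2\vp(x_0)$ has positive trace on $\nu^\perp$. The function $\vp_1(x):=\vp(x+x_0-z)-d(x_0)$ vanishes at $z$ and is nonpositive on $Z$ near $z$. Set
\[
\Phi:=\vp_1+A\vp_1^2-\eta|x-z|^2.
\]
By \eqref{eq.block}, $D^2\Phi(z)\in\Gamma_2$ for small $\eta>0$ and large $A$. The functions $f_j-\Phi$ have local minimum points tending to $z$, at which $D^2f_j\geq D^2\Phi$. This contradicts $\s_2(D^2f_j)\to0$.

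\smallskip
\emph{Step 4. Stable minimal hypersurfaces around $Z$.}
Fix $x_0\in E$, $0<r<d(x_0)$ and a large $\rho$. Choose a smooth $h$ with $0\leq h\leq1/r$ and $\{h>0\}=B_r(x_0)$. Let $Z_\ve:=\{d<\ve\}$, which has locally finite perimeter for almost every $\ve$. For small such $\ve$, let $F_\ve$ minimize
\[
\operatorname{Per}(F;B_{2\rho})+\int_Fh
\]
among the sets $F\supset Z_{\ve/2}$ that agree with $Z_\ve$ outside $\overline{B_\rho}$.

In $E$ the function $d$ is locally semiconcave. So $Dd$ is a unit vector field of locally bounded variation, with nonpositive divergence by Step 3. For almost every $\ve$, its trace on $\partial Z_\ve$ is the outer normal. The divergence theorem on $Z_\ve\setminus F_\ve$ gives $\operatorname{Per}(Z_\ve;B_{2\rho})\leq\operatorname{Per}(Z_\ve\cap F_\ve;B_{2\rho})$. By submodularity of the perimeter, $F_\ve\cup Z_\ve$ is also a minimizer, so we may assume $F_\ve\supset Z_\ve$. The obstacle is then not touched. Hence $\partial F_\ve\cap B_\rho$ is smooth and is a stable critical point of the functional. Comparison with $F_\ve\cup B_s(x)$ bounds its area in any ball $B_s(x)\subset B_\rho$ by $C(n)s^{n-1}$.

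Let $\zeta\geq0$ be a cutoff equal to $1$ on $B_{2\rho}$. By the coarea formula and the definition of $\mu$, we can let $\ve\to0$ along a sequence with $\int\zeta|D1_{Z_\ve}|\leq\int\zeta\,d\mu+o(1)$. Applying \eqref{eq.trace} to $\zeta$ times a mollification of $1_{F_\ve}$, we obtain
\[
\int\zeta\,d\mu\leq\int\zeta|D1_{F_\ve}|+\int_{Z_\ve\setminus Z}|D\zeta|
\leq\int\zeta|D1_{Z_\ve}|-\int_{F_\ve}h+o(1).
\]
Therefore $\int_{F_\ve}h\to0$.

We use Lemma \ref{lem.SS}(1) near the support of $h$ and Lemma \ref{lem.SS}(2) elsewhere. The hypersurfaces $\partial F_\ve$ converge locally smoothly in $B_\rho$ to an embedded hypersurface $\Sigma$, which misses $B_r(x_0)$. Since $h$ and $Dh$ vanish on $\Sigma$, it is minimal and stable. So its curvature in $B_{\rho/2}$ is at most $C(n)/\rho$. Also $x_0\notin F_\ve$ for small $\ve$, so every path in $B_\rho$ from $x_0$ to $Z$ meets $\Sigma$.

\smallskip
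\emph{Step 5. Conclusion.}
Let $\rho\to\infty$ and $r\to d(x_0)$. The embedded hypersurfaces $\Sigma$ converge to a union of parallel hyperplanes. Thus $B_{d(x_0)}(x_0)\subset S\subset E$, where $S$ is the interior of a slab. A point $z\in Z$ nearest to $x_0$ lies on a boundary hyperplane $\Pi$ of $S$. In $S\cap\{\dist(\cdot,\Pi)<d(x_0)\}$, the function $d-\dist(\cdot,\Pi)$ is nonnegative and superharmonic, and it vanishes on the segment from $z$ to $x_0$. So it vanishes identically, and $\Pi\subset Z$.

Hence each point of $E$ lies on a hyperplane contained in $E$ and parallel to a hyperplane contained in $Z$. All these hyperplanes must be parallel. After a rotation, $E=\R^{n-1}\times J$ with $J\subset\R$ open.

Test \eqref{eq.trace} with $\zeta(y/L)\theta(x_n)$ and let $L\to\infty$. This gives $\sum\theta(t)\leq\int_J|\theta'|$ for $0\leq\theta\in C_c^1(\R)$, where the sum runs over the endpoints of the components of $J$, with multiplicity. So there are at most two endpoints. If $J$ had a bounded component, it would be the only one, and a function $\theta$ equal to $1$ on it would give $2\leq0$. Thus $\R\setminus J$ is an interval.
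\end{proof}

\subsection{Narrow valleys}

Given $\tau>0$, a \emph{crossing over} a set $O\subset\R^{n-1}$ is a path in $O\times[-\tau,\tau]$ joining the planes $\{x_n=\tau\}$ and $\{x_n=-\tau\}$. The walls mentioned in the introduction are crossings inside a superlevel set. We first localize them.

\begin{lemma}\label{lem.local}
There is $c_1(n)>0$ such that the following holds if $\tau\leq c_1\rho$ and $f\in\cP$ in the $\rho$-neighborhood of $O\times[-\tau,\tau]$.
\begin{enumerate}
\item Each $x\in O\times[-\tau,\tau]$ with $f(x)>h$ is joined to one of the two planes by a path in $\{f>h\}\cap B_\rho(x)\cap\{|x_n|\leq\tau\}$.
\item If $\{f>h\}$ contains a crossing over $O$, then it contains one over $B'_\rho(y)$ for some $y\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem.volume}, the component of $x$ in $\{f>h\}\cap B_\rho(x)$ is too large to lie between the planes. This proves (1). Call $x$ an \emph{upper} or a \emph{lower} point according to the plane reached in (1). Both properties are open, and a crossing contains points of both kinds. So some point of the crossing is both upper and lower.
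\end{proof}

\begin{lemma}\label{lem.pass}
Let $\tau\leq c_1/2$ and $a<b$. Let $g$ be a Morse function in $B_5$ which belongs to $\cP$ where $|y|>3/2$. Suppose that:
\begin{enumerate}
\item $g>b$ on $B'_4\times\{\pm\tau\}$, and $\{g>b\}$ contains no crossing over $B_4'$;
\item $\{g>a\}$ contains a crossing over $B_1'$, but none over $\{3/2<|y|<4\}$.
\end{enumerate}
Then $g$ has a critical point of index $n-1$ in $\overline{B_3'}\times[-\tau,\tau]$ at which $g>a$.
\end{lemma}

\begin{proof}
Let $s\in(a,b]$ be the supremum of those $h$ for which $\{g>h\}$ contains a crossing over $B_3'$. A Hausdorff limit of crossings is a compact connected subset of $\{g\geq s\}$ joining the planes. Suppose it contains no critical point of index $n-1$. It contains no local maximum point at level $s$, since those are isolated in $\{g\geq s\}$. By the Morse lemma, each of its points has arbitrarily small neighborhoods in which $\{g>s\}$ is connected and dense in $\{g\geq s\}$. So $\{g>s\}$ contains a crossing $\gamma$ over $B'_{7/2}$, which we run downwards.

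Apply Lemma \ref{lem.local} with $\rho=1/2$ and $h=s$. Each point of $\gamma$ with $|y|\geq2$ is upper or lower, and by (2) it is not both. Let $t_1$ be the last time at which $\gamma$ is on the upper plane or at an upper point with $|y|\geq2$. Let $t_2$ be the first later time at which it is on the lower plane or at a lower point with $|y|\geq2$. On $[t_1,t_2]$ we have $|y|\leq2$. Joining $\gamma(t_1)$ and $\gamma(t_2)$ to their planes, we get a crossing over $B_3'$ on which $\min g>s$. This contradicts the definition of $s$.
\end{proof}

The next lemma is the key one. It says that a wall of bounded height cannot rise far above the typical level of the floor.

\begin{lemma}\label{lem.wall}
For each $M\geq2$ there is $\theta=\theta(n,M)>0$ with the following property. Let $\tau\leq\theta$, let $f\in\cP$ in $B_5$ satisfy $f>2M+1$ on $B_4'\times\{\pm\tau\}$, and assume
\[
\Big|\Big\{y\in B_4':\ \min_{|x_n|\leq\tau}f(y,x_n)>0\Big\}\Big|\leq\theta.
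\]
If $\{f>M\}$ contains no crossing over $B_4'$, then $\{f>2\}$ contains none over $B_1'$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^1(B_4')$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_3'$. Take a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. We integrate over $B_4'\times[-\tau,\tau]$. Since $|X_f|\leq1$,
\[
\int\zeta\dv X_f\leq2\int_{B_4'}\zeta+C\tau.
\]
On the other hand, $X_f\cdot Df\geq|\partial_nf|-1$ and $\chi(f)=0$ on both planes, so
\[
\int\zeta\chi(f)\dv X_f\geq\int\zeta|\partial_n\chi(f)|-C\tau\geq2\int_{B_4'}\zeta-2\theta-C\tau.
\]
Subtracting and using \eqref{eq.div}, we find
\begin{equation}\label{eq.high}
\int_{\{f\geq1\}\cap(B_3'\times[-\tau,\tau])}\frac{\Delta f}{(1+|Df|^2)^{3/2}}\leq C\theta.
\end{equation}

Suppose that $\{f>2\}$ contains a crossing over $B_1'$. Fix a smooth $\vp(y)\in[0,M]$ which vanishes on $B_1'$ and equals $M$ for $|y|\geq3/2$. For almost every $\xi\in B_{1/10}$, the function $g:=f-\vp-\xi\cdot x$ is Morse, and Lemma \ref{lem.pass} applies with $a=3/2$ and $b=M+1/2$. At the resulting critical point, $f\geq1$ and $|Df|\leq C_M$. Moreover $n-1$ eigenvalues of $D^2f$ are at most $C_M$ there. Their sum is nonnegative, so they are bounded, and hence $|\det D^2(f-\vp)|\leq C_M(1+\Delta f)$. The area formula for $D(f-\vp)$ and \eqref{eq.high} give $|B_{1/10}|\leq C_M\theta$. This is false for small $\theta$.
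\end{proof}

Let $f_j\in\cP$ and $\tau_j\to0$. We call $(f_j)$ a \emph{valley} with \emph{floor} $m$ if
\[
f_j(\cdot,\pm\tau_j)\to\infty\ \text{locally uniformly},\qquad
\min_{|x_n|\leq\tau_j}f_j(\cdot,x_n)\rightsquigarrow m\ \text{in }\R^{n-1}.
\]
The valley is \emph{sealed} if $m$ is finite and, for every $y_0$ and every $h>m(y_0)$, there is $r>0$ such that $\{f_j>h\}$ contains no crossing over $B_r'(y_0)$ for large $j$. Adding $q(y)+Kx_n^2\in\cP$ to a sealed valley gives a sealed valley with floor $m+q$. The following is an analogue of Kiselman's minimum principle \cite{K78}.

\begin{lemma}\label{lem.sealed}
The floor $m$ of a sealed valley is continuous and subharmonic, and the minima converge to it locally uniformly. If $O$ is compact and $h>\max_Om$, then $\{f_j>h\}$ contains no crossing over $O$ for large $j$.
\end{lemma}

\begin{proof}
Vertical segments are crossings. This gives upper semicontinuity and uniform convergence. The last assertion follows from Lemma \ref{lem.local}(2) and a finite covering.

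If $m$ is not subharmonic, there is a quadratic $q$ with $\Delta'q<0$ such that $m-q$ has a strict local maximum equal to $0$. After a translation and a dilation, the maximum is at the origin and is strict in $\overline{B_4'}$. Put $g_j:=f_j-q+Kx_n^2-\xi_j\cdot x$, where $K$ is large and $\xi_j\to0$ is chosen so that $g_j$ is Morse. By what we have just proved, Lemma \ref{lem.pass} applies for large $j$, with $b=1$ and some $a<0$ close to $0$. But every sum of $n-1$ eigenvalues of $D^2g_j$ is positive, so no critical point has index $n-1$.
\end{proof}

The hypothesis on the floor in Lemma \ref{lem.wall} will come from sliding paraboloids.

\begin{lemma}\label{lem.ABP}
Let $m_j$ be locally semiconcave, with $m_j\rightsquigarrow m\not\equiv+\infty$ in $\R^N$. Assume the following for all $K,\eta>0$ and large $j$: no quadratic $\vp$ with $|D^2\vp|\leq K$ and $\Delta\vp\geq\eta$ touches $m_j$ from below at a point of $B_K\cap\{m_j\leq K\}$. Then $m$ is superharmonic, and
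\[
\liminf_j|\{m_j<h\}\cap O|\geq|\{m<h\}\cap O|
\]
for every $h\in\R$ and every bounded open set $O$.
\end{lemma}

\begin{proof}
The hypothesis makes $m$ a viscosity supersolution of the Laplace equation. Let $A\subset\{m<h\}\cap O$ be compact. For $\xi\in A$, minimize $m_j+\frac K2|\cdot-\xi|^2$ over $\overline O$. For large $K$, and then large $j$, the minimum is less than $h$, and the set $T_j$ of minimum points lies in $\{m_j<h\}\cap O$. By semiconcavity, the map $x\mapsto\xi=x+Dm_j/K$ is Lipschitz on $T_j$. Almost everywhere on $T_j$ we have $D^2m_j\geq-KI$. Also $\Delta m_j\leq1$ there for large $j$, since otherwise we could lower $D^2m_j$ to a forbidden Hessian of trace $1$. Hence $|A|\leq(1+\frac1{NK})^N|T_j|$. Let $j\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{lemma}\label{lem.floor}
Let $f_j\in\cS$ and $f_j\rightsquigarrow f_*\not\equiv+\infty$, with $f_*=+\infty$ on $\{x_n\neq0\}$. If $\tau_j\to0$ slowly enough, then $(f_j)$ is a valley whose floor $f_*(\cdot,0)$ is superharmonic. If the floor vanishes identically, the minima tend to $0$ locally in measure.
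\end{lemma}

\begin{proof}
Choose $\tau_j$ so that $f_j\to\infty$ locally uniformly on $\{|x_n|\geq\tau_j\}$. Then $(f_j)$ is a valley with the stated floor. The functions $m_j:=\min_{|x_n|\leq\tau_j}(f_j-x_n^2/\tau_j)$ are semiconcave, and differ from the minima of $f_j$ by at most $\tau_j$. Suppose a quadratic $\vp$ as in Lemma \ref{lem.ABP} touches $m_j$ from below. Then $\vp+x_n^2/\tau_j$ touches $f_j$ from below at a point with $|x_n|<\tau_j$. By \eqref{eq.block}, this contradicts $f_j\in\cS$ for large $j$. So Lemma \ref{lem.ABP} applies.
\end{proof}

We also need to treat sequences that remain bounded on one side of the hyperplane.

\begin{lemma}\label{lem.side}
Let $f_j\in\cP$ be locally uniformly bounded in $\{-s_0<x_n<0\}$. Suppose that $\tau_j\to0$ and $(\min_{|x_n|\leq\tau_j}f_j)_+\to0$ in measure on $B_4'$. Then there are $s,C>0$ such that $f_j\leq C|x_n|+o(1)$ locally uniformly in $B_3'\times(-s,0)$.
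\end{lemma}

\begin{proof}
Take a small $s<s_0$, and choose $C$ so that $g_j:=f_j+Cx_n<0$ on $B_4'\times\{-s\}$. Let $h>0$ be a regular value of all $g_j$ and of their restrictions to $\{x_n=\pm\tau_j\}$. Put
\[
G:=\{g_j>h\},\qquad G_r:=G\cap\big(B_r'\times(-s,-\tau_j)\big),\qquad V_j(r):=|G_r|.
\]
Outside a set of $y$ of measure $o(1)$, the segment $\{y\}\times[-\tau_j,\tau_j]$ meets $\{g_j<h\}$. It then meets $\partial G$ at least once for each of its endpoints in $G$. Combining this with \eqref{eq.area} in $B_r'\times(-s,\tau_j)$, we get $\operatorname{Per}(G_r)\leq2V_j'(r)+o(1)$ for almost every $r<4$.

If $V_j(3)$ did not tend to zero, the isoperimetric inequality would give $(V_j^{1/n})'\geq c(n)$ on $(3,4)$ along a subsequence. This is impossible for small $s$, because $V_j(4)\leq|B_4'|s$. So $V_j(3)\to0$. By Lemma \ref{lem.volume}, $g_j\leq h$ on any given compact subset of $B_3'\times(-s,0)$ for large $j$.
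\end{proof}

\subsection{A Harnack inequality}

We now remove the bound on the height of the walls. For a function $u$, let $H(x,r)$ be the supremum of those $h$ for which some component of $\{u>h\}\cap B_r(x)$ contains $B_{r/2}(x)$ in its convex hull.

\begin{proposition}\label{prop.Harnack}
There is $C_1=C_1(n)$ such that, if $u\in\cS$ and $u\geq0$ in $B_{C_1r}(x)$, then
\[
H(x,r)\leq C_1\big(u(x)+r^2\big).
\]
\end{proposition}

\begin{proof}
Put $N(x,r):=H(x,r)/(u(x)+r^2)$. We claim that there is $L=L(n)$ with the following property. If $0\leq u\in\cS$ in $B_L$ and $N(0,1)\geq L$, then some $\bar x\in B_5$ satisfies
\begin{equation}\label{eq.step}
H(\bar x,1/2)\geq2H(0,1),\qquad N(\bar x,1/2)\geq N(0,1).
\end{equation}
The claim implies the proposition with $C_1=L+11$. Indeed, by quadratic rescaling we may take $x=0$ and $r=1$. If $N(0,1)\geq L$, iteration gives balls in $B_{11}$ on which $H$ tends to infinity, although $u$ is bounded there.

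Suppose that the claim fails for $u_j$ with $L=j$. Put $a_j:=u_j(0)+1$ and $H_j:=H(0,1)$, and let $f_j:=u_j/H_j\rightsquigarrow f_*\geq0$. By Proposition \ref{prop.slab}, the limit of $u_j/a_j$ is finite on a dense subset of a slab $Z_1\ni0$. After a rotation, $Z_1\supset\Pi:=\{x_n=0\}$. Since $H_j/a_j\to\infty$, we have $Z_1\subset Z:=\{f_*=0\}$. By the definition of $H_j$,
\begin{equation}\label{eq.path}
\{f_j>1/2\}\cap B_1\ \text{contains a path from }\{x_n=-1/3\}\text{ to }\{x_n=1/3\}.
\end{equation}

If $\Lambda_j\to\infty$ slowly, then $\Lambda_jf_j\in\cS$, and its limit is $0$ on $Z$ and $+\infty$ elsewhere. By Proposition \ref{prop.slab}, $Z$ is a slab and $f_j\to0$ locally uniformly in $\inte Z$. In view of \eqref{eq.path}, $Z=Z_1=\Pi$. Lemma \ref{lem.floor} now shows that $\min_{|x_n|\leq\tau_j}f_j\to0$ locally in measure if $\tau_j\to0$ slowly.

Suppose $f_*$ were finite at a point outside $\Pi$. By Proposition \ref{prop.slab}, the $f_j$ would be locally uniformly bounded in an open slab adjacent to $\Pi$. Lemma \ref{lem.side} would then contradict \eqref{eq.path}. So we may assume that $f_j\to\infty$ locally uniformly on $\{|x_n|\geq\tau_j\}$.

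Since $Z_1=\Pi$, there is $A_1\geq1$ such that, for large $j$, each point of $B_4'\times\{0\}$ is within $1/8$ of $\{u_j\leq A_1a_j\}$. Let $A:=A_1+1$. Apply Lemma \ref{lem.wall} to $8f_j-1$ with $M=8A$. By \eqref{eq.path}, the set $\{f_j>A\}$ contains a crossing over $B_4'$ for large $j$. By Lemma \ref{lem.local}, it contains one over $B'_{1/8}(y)$ for some $y\in B_4'$.

Choose $\bar x$ within $1/8$ of $(y,0)$ with $u_j(\bar x)\leq A_1a_j$. The crossing connects the two parts of $B_{1/2}(\bar x)\cap\{|x_n|\geq\tau_j\}$, on which $f_j>A$. So $H(\bar x,1/2)\geq AH_j$, and \eqref{eq.step} holds. This is a contradiction.
\end{proof}

\subsection{Flatness at infinity}

From now on, suppose that $u$ is a nonquadratic $2$-convex solution of \eqref{eq.s2} satisfying \eqref{eq.lower}. We normalize $u(0)=0$ and set $u_R(x):=R^{-2}u(Rx)$.

We say that $u_R$ is \emph{$\delta$-flat} if, after a rotation, there is a harmonic polynomial $Q(y)$ of degree at most two such that
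\begin{gather}
u_R-Q\geq|x_n|-\delta\quad\text{in }B_2,\label{eq.flat1}\\
\{u_R-Q>\delta\}\cap B_2\ \text{contains no path from }\{x_n=-1\}\text{ to }\{x_n=1\}.\label{eq.flat2}
\end{gather}
In that case, every vertical line over $\overline{B_1'}$ contains a point with
\begin{equation}\label{eq.low}
u_R-Q\leq\delta,\qquad|x_n|\leq2\delta.
\end{equation}
For $\delta\leq1\leq R$ it follows that $Q(0)\leq1$ and $Q\geq-C$ in $B_1'$. So the coefficients of $Q$ are bounded in terms of $n$ and $C_0$.

Let $\delta(R)$ be the infimum of those $\delta$ for which $u_R$ is $\delta$-flat. It is positive. Otherwise we would get $u_R-Q\geq|x_n|$ with equality at $0$, which is impossible for a smooth function.

\begin{proposition}\label{prop.flat}
We have $\delta(R)\to0$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Let $R_j\to\infty$ and $u_j:=u_{R_j}\rightsquigarrow u_*$. Then $u_*\geq-C_0|x|^2$ and $u_*(0)=0$. Let $Z$ be the slab of Proposition \ref{prop.slab}. If $0\in\inte Z$, then Lemma \ref{lem.LW} bounds $D^2u$ on $\R^n$, and $u$ is quadratic. So, after a rotation,
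\[
\Pi:=\{x_n=0\}\subset Z\subset\{x_n\leq0\}.
\]
Put $Q:=u_*(\cdot,0)$. If $Z=\Pi$, set $\Lambda_j:=0$. Otherwise let $\Lambda_j\to\infty$ so slowly that $u_j-\Lambda_jx_n$ and $u_j-2\Lambda_jx_n$ both have the limit $Q$ on $\Pi$ and $+\infty$ elsewhere. In either case, Lemma \ref{lem.floor} shows that $f_j:=u_j-\Lambda_jx_n$ is a valley with superharmonic floor $Q$. We may assume that $f_j\to\infty$ locally uniformly on $\{|x_n|\geq\tau_j\}$.

We show that this valley is sealed. Let $Q(y_0)<\infty$, and choose $x_j\to(y_0,0)$ with $f_j(x_j)\to Q(y_0)$. Suppose that $f_j\geq Q(y_0)-\eta$ in $B_{C_1r}(x_j)$ for large $j$. By Proposition \ref{prop.Harnack}, for large $j$ the set
\[
\{f_j>Q(y_0)+C_1(2\eta+r^2)\}
\]
contains no crossing over $B'_{r/2}(y_0)$. Indeed, a crossing would connect the two parts of $B_r(x_j)\cap\{|x_n|\geq\tau_j\}$. Taking $y_0=0$, any $r$ and large $\eta$, we see that $Q$ is finite. Taking any $y_0$, small $\eta$ and then small $r$, we see that the valley is sealed.

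By Lemma \ref{lem.sealed}, $Q$ is harmonic. Since $Q\geq-C_0|y|^2$, it is a polynomial of degree at most two. Fix $K$ with $Kx_n^2-Q\in\cP$.

Suppose $Z\neq\Pi$. At the minimum points of $f_j$ on vertical segments we have $f_j\leq Q+o(1)$ and $f_j-\Lambda_jx_n\geq Q-o(1)$, hence $u_j\leq Q+o(1)$. By Lemma \ref{lem.LW}, $u_j\to u_*$ smoothly in $\inte Z$. Lemma \ref{lem.side}, applied to $u_j-Q+Kx_n^2$, shows that $w:=u_*-Q$ satisfies $w(\cdot,-s)\leq Cs$ in $B_3'$ for small $s>0$. As $w(\cdot,-s)$ is subharmonic and $w(0,-s)\geq-C_0s^2$, we get $\int_{B_1'}|w(\cdot,-s)|\leq Cs$.

We now argue as in the classical proof of strict convexity in the plane. For a mollifier $\phi$ on $B_1'$, put
\[
W(s):=\int w(y,-s)\phi(y)\,dy,\qquad M(s):=\int D^2u_*(y,-s)\phi(y)\,dy.
\]
Then $|W|\leq Cs$, $M_{nn}=W''$ and $0<\tr M'=\int w\Delta'\phi\leq Cs$. Concavity gives $\s_2(M)\geq1$, while $\s_2(M')\leq\frac12(\tr M')^2$. By \eqref{eq.block}, $W''\geq c/s$ for small $s$. So $W'(s)\to-\infty$ as $s\to0$, which contradicts $|W|\leq Cs$.

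Thus $Z=\Pi$ and $f_j=u_j$. For any $\delta>0$ and large $j$, \eqref{eq.flat1} follows from $u_j\rightsquigarrow u_*$. Property \eqref{eq.flat2} follows from Lemma \ref{lem.sealed} applied to $u_j-Q+Kx_n^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

By Proposition \ref{prop.flat}, we can choose $R_j\to\infty$ with $\delta(R)\leq2\delta(R_j)$ for all $R\geq R_j$. Put $\delta_j:=3\delta(R_j)\to0$. Let $u_j$ be $u_{R_j}$, rotated so that \eqref{eq.flat1} and \eqref{eq.flat2} hold with $\delta_j$ and a polynomial $Q_j\to Q$. Define
\[
v_j(y,t):=\frac{u_j(y,\delta_jt)-Q_j(y)}{\delta_j},\qquad
c_*:=1+\tfrac12|D^2Q|^2.
\]
By \eqref{eq.block}, uniformly for $\Phi(y,t)$ with bounded Hessian,
\begin{equation}\label{eq.limit}
\s_2\Big(D^2\big[Q_j+\delta_j\Phi(y,x_n/\delta_j)\big]\Big)
=\Phi_{tt}\Delta'\Phi-|D_y\Phi_t|^2+1-c_*+o(1).
\end{equation}
Crossings will refer to $\tau_j:=\sqrt{\delta_j}$, and we identify $(y,t)$ with $(y,x_n)=(y,\delta_jt)$.

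\smallskip
\emph{Step 1. Growth.}
We first compare two consecutive scales. Let $u_R$ be $\delta$-flat with normal $e_n$ and polynomial $Q^0$. Let $u_{2R}$ be $\delta$-flat with normal $e$ and polynomial $Q^1$, the latter rescaled to the variables of $u_R$. We may assume $e\cdot e_n\geq0$. Combining \eqref{eq.low} at each scale with \eqref{eq.flat1} at the other gives
\[
Q^0-Q^1\geq2|x\cdot e|-C\delta\ \text{ on }B_1'\times\{0\},\qquad (Q^0-Q^1)(0)\leq C\delta.
\]
Also $|\Delta'(Q^0-Q^1)|\leq C|e-e_n|^2$. Averaging over a small fixed sphere in $B_1'$ gives $|e-e_n|\leq C\delta$. The same inequalities then show that the coefficients of $Q^0-Q^1$ are $O(\delta)$.

Now sum over the scales $2^iR_j$, $0\leq i\leq l$. With $\rho=2^l\geq2$, \eqref{eq.flat1} at scale $\rho R_j$ yields
\begin{equation}\label{eq.growth}
v_j\geq\rho|t|-Cl\rho^2\qquad\text{for }|y|\leq\rho,\ |t|\leq2/\delta_j.
\end{equation}
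Moreover, for large $j$,
\begin{equation}\label{eq.nocross}
\{v_j>Cl\rho^2\}\ \text{contains no crossing over }B_\rho'.
\end{equation}
Indeed, such a crossing, extended by two segments in the normal direction of scale $\rho R_j$, would violate \eqref{eq.flat2} at that scale.

\smallskip
\emph{Step 2. The partial Legendre transform.}
Set
\[
m_j(y,p):=\min_{|t|\leq2/\delta_j}\big(v_j(y,t)-pt\big).
\]
By Step 1, the $m_j$ and the minimizing $t$ are locally uniformly bounded. The $m_j$ are locally semiconcave. In the variable $p$ they are concave and locally uniformly Lipschitz. Let $m_j\rightsquigarrow m$. Then $m$ is finite, it is concave in $p$, and
\begin{equation}\label{eq.m}
m\geq-Cl\rho^2\ \text{ for }|y|,|p|\leq\rho=2^l,\qquad m(0,p)\leq0\ \text{ for all }p.
\end{equation}

Let $\mathcal L:=\Delta'+c_*\partial_p^2$. If $\vp(y,p)$ is quadratic with $\vp_{pp}<0$, then $\Phi(y,t):=\max_p(\vp+pt)$ is quadratic, $\Phi_{tt}=-1/\vp_{pp}$, and
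\begin{equation}\label{eq.Legendre}
\Phi_{tt}\Delta'\Phi-|D_y\Phi_t|^2-c_*=\Phi_{tt}\,\mathcal L\vp.
\end{equation}
Suppose that a quadratic $\vp$ with $|D^2\vp|\leq K$ and $\mathcal L\vp\geq\eta$ touches $m_j$ from below in $B_K$. Then $\vp_{pp}\leq0$. Lowering $\vp$, we may assume $\vp_{pp}\leq-\eta/(2c_*)$ and $\mathcal L\vp\geq\eta/2$. Now $\Phi$ touches $v_j$ from below. For large $j$ the Hessian in \eqref{eq.limit} has positive trace and $\s_2>1$, which is impossible. So, after a dilation in $p$, Lemma \ref{lem.ABP} applies to $m_j$. In particular $\mathcal Lm\leq0$.

\smallskip
\emph{Step 3. The tilted valleys are sealed.}
Fix $K$ with $Kx_n^2-Q_j\in\cP$ for all $j$. For each $p$, the functions
\[
f_j^p:=\delta_j^{-1}\big(u_j-Q_j-px_n+Kx_n^2\big)=v_j-pt+K\delta_jt^2
\]
form a valley with floor $m(\cdot,p)$. Fix $(y_0,p_0)$ and $\eta>0$, and put $m_0:=m(y_0,p_0)$. By \eqref{eq.growth} and \eqref{eq.nocross}, there is $M\geq2$ such that $\{f_j^{p_0}>m_0+2\eta+M\eta\}$ contains no crossing over $B_1'(y_0)$ for large $j$. Let $\theta=\theta(n,M)$ be given by Lemma \ref{lem.wall}.

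By lower semicontinuity and the mean value inequality, $\{m<m_0+\eta\}$ has density one at $(y_0,p_0)$. Use Lemma \ref{lem.ABP} in $B'_{4r}(y_0)\times(p_0-r,p_0+r)$, Fubini's theorem, and the Lipschitz bound in $p$. For small $r$ and large $j$ we get
\[
\Big|\Big\{y\in B'_{4r}(y_0):\ \min_{|x_n|\leq\tau_j}f_j^{p_0}>m_0+2\eta\Big\}\Big|\leq\theta r^{n-1}.
\]
Apply Lemma \ref{lem.wall} to $(f_j^{p_0}-m_0-2\eta)/\eta$, dilated by the factor $1/r$ about $(y_0,0)$. It shows that $\{f_j^{p_0}>m_0+4\eta\}$ contains no crossing over $B_r'(y_0)$. So all these valleys are sealed. By Lemma \ref{lem.sealed}, $m$ is continuous and each $m(\cdot,p)$ is subharmonic.

\smallskip
\emph{Step 4. Convergence of $v_j$.}
Put $U(y,t):=\sup_p(m(y,p)+pt)$. We claim that $v_j\to U$ locally uniformly in the interior of $\{U<\infty\}$. Let $(y_j,t_j)\to(y_0,t_0)$, a point of this interior. Clearly $\liminf v_j(y_j,t_j)\geq U(y_0,t_0)$.

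For the upper bound, call a pair $(s,a)\in\R^2$ \emph{unavoidable} if for each $\eta>0$ there is $r>0$ such that, for large $j$, every crossing over $B_r'(y_0)$ meets
\[
\{|t-s|<\eta,\ v_j<a+\eta\}.
\]
Suppose that $m(y_0,\cdot)$ has derivative $-s$ at $p$. Then $(s,m(y_0,p)+ps)$ is unavoidable. Indeed, fix a small $\kappa>0$. By Step 3, every crossing over a small ball about $y_0$ meets $\{v_j-pt\leq m(y_0,p)+\kappa^2\}$ for large $j$. At such a point, the inequalities $v_j-(p\pm\kappa)t\geq m_j(y,p\pm\kappa)$ force $|t-s|$ to be small with $\kappa$.

Next let $(s_1,a_1)$ and $(s_2,a_2)$ be unavoidable, with $s_1<t_0<s_2$, and write $a_i=ps_i+a$. We show that
\begin{equation}\label{eq.chord}
\limsup v_j(y_j,t_j)\leq pt_0+a.
\end{equation}
Otherwise $f_j^p>a+\ve$ at $(y_j,t_j)$ along a subsequence, for some $\ve>0$. By Lemma \ref{lem.local}(1), a path in $\{f_j^p>a+\ve\}$, lying over an arbitrarily small ball about $y_0$, joins this point to one of the planes, say the upper one. Add the vertical segment down to the lower plane. The resulting crossing meets $\{|t-s_2|<\eta,\ v_j<a_2+\eta\}$, and for small $\eta$ it does so on the original path. There $f_j^p<a+(1+|p|)\eta+o(1)$, a contradiction.

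By \eqref{eq.chord}, the unavoidable pairs form a convex set. The concave function $m(y_0,\cdot)$ is the infimum of its tangent lines at points of differentiability. Hence, near $t_0$, the graph of $U(y_0,\cdot)$ is the lower boundary of the convex hull of the pairs found above. Applying \eqref{eq.chord} with $s_1,s_2\to t_0$ proves the claim.

\smallskip
\emph{Step 5. The function $m$ is a quadratic polynomial.}
Suppose that a quadratic $\vp$ with $\mathcal L\vp<0$ touches $m$ strictly from above at $(y_0,p_0)$. By Step 3, $\Delta'\vp\geq0$, so $\vp_{pp}<0$. Define $\Phi$ as in Step 2, and put $t_0:=-\vp_p(y_0,p_0)$. For $(y,t)$ near $(y_0,t_0)$, concavity and continuity show that the supremum defining $U$ is attained near $p_0$. So $U$ is finite near $(y_0,t_0)$, and $\Phi$ touches it strictly from above there. By Step 4, $v_j-\Phi$ has a local maximum for large $j$. Then the left side of \eqref{eq.limit} is at least $1$, which contradicts \eqref{eq.Legendre}.

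Thus $\mathcal Lm=0$. By \eqref{eq.m} and Liouville's theorem,
\[
m(y,p)=q(y)-p\,\ell(y)-\frac a2p^2,
\]
where $\ell$ is affine, $q$ is quadratic, $a\geq0$ and $\Delta'q=c_*a$.

\smallskip
\emph{Step 6. The contradiction.} There are two cases.

\emph{Case 1. $a=0$.}
Here $q$ is harmonic, and $\ell(0)=0$ by \eqref{eq.m}. A rotation by an angle $O(\delta_j)$ gives coordinates $(\tilde y,\tilde x_n)$ which satisfy, in $B_2$,
\[
\tilde x_n=x_n-\delta_j\ell(y)+O(\delta_j^2),\qquad\tilde y=y+O(\delta_j|x_n|+\delta_j^2).
\]
Put $\tilde Q_j:=(Q_j+\delta_jq)(\tilde y)$. From $m_j(\cdot,\pm2)\geq m(\cdot,\pm2)-o(1)$ we get $v_j\geq q+2|t-\ell|-o(1)$. Hence
\[
u_j-\tilde Q_j\geq|\tilde x_n|-o(\delta_j)\quad\text{in }B_2.
\]
For large $K'$, the valley $f_j^0-q+K'x_n^2$ is sealed and has floor $0$. By Lemma \ref{lem.sealed}, for each $\eta>0$ and large $j$, the set $\{u_j-\tilde Q_j>\eta\delta_j\}$ contains no crossing over $\overline{B_2'}$. So $\delta(R_j)=o(\delta_j)$, contrary to $\delta_j=3\delta(R_j)$.

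\emph{Case 2. $a>0$.}
Now $U=q+(t-\ell)^2/(2a)$, and $v_j\to U$ locally uniformly in $\R^n$ by Step 4. Let $\mathcal K_j$ be the set of matrices $D^2\Phi$ for which the Hessian in \eqref{eq.limit} lies in $\Gamma_2\cap\{\s_2\geq1\}$. Put $F_j(M):=\max\{s:M-sI\in\mathcal K_j\}$. Then $F_j$ is nondecreasing and $F_j(D^2v_j)=0$.

At $U$, the expression $\Phi_{tt}\Delta'\Phi-|D_y\Phi_t|^2$ equals $c_*>0$, and its derivative with respect to $D^2\Phi$ is
\[
\begin{pmatrix}U_{tt}I&-D_yU_t\\-D_yU_t^{\,T}&\Delta'U\end{pmatrix}>0.
\]
The left side of \eqref{eq.limit} is a quadratic polynomial in $D^2\Phi$ whose coefficients converge. By the implicit function theorem, near $D^2U$ the $F_j$ converge smoothly to a uniformly elliptic function that vanishes at $D^2U$. Apply Lemma \ref{lem.Savin} to $v_j-U+\frac12F_j(D^2U)|(y,t)|^2$. It gives $\partial_t^2v_j(0)\to1/a$. Therefore
\[
|D^2u(0)|\geq\partial_n^2u_j(0)=\delta_j^{-1}\partial_t^2v_j(0)\to\infty,
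\]
which is absurd. Theorem \ref{thm.main} is proved. \qed

\section{Nonquadratic solutions in dimension eight}\label{sec.example}

\begin{proof}[Proof of Theorem \ref{thm.example}]
Put $r:=|x|$ and $z:=(|x'|^2-|x''|^2)/r^2$, so that $P=r^{128}z^{38}$. Consider $W=r^\kappa\psi(z)$, where $z\neq0$ and $\psi>0$. Set $B:=z\psi'/\psi$ and $\omega:=(1-z^2)/z^2$. In the plane spanned by $x'$ and $x''$, the matrix $r^2W^{-1}D^2W$ has, in the polar frame, the diagonal entries
\[
\kappa(\kappa-1),\qquad\kappa-4B+4\omega(zB'+B^2-B),
\]
and an off-diagonal entry whose square is $4\omega(\kappa-1)^2B^2$. Its remaining eigenvalues are $\kappa-2B\pm2B/z$, each with multiplicity three. Hence
\begin{align}
r^2W^{-1}\Delta W&=\kappa(\kappa+6)-16B+4\omega(zB'+B^2-B),\label{eq.trW}\\
r^4W^{-2}\s_2(D^2W)&=4\omega\big[(\kappa^2+5\kappa-12B)zB'+I(B)\big]+J(B),\label{eq.sW}
\end{align}
where
\[
I(B)=B\big(-12B^2+(7\kappa+8)B-\kappa^2-5\kappa\big),\qquad
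J(B)=7\kappa^2(\kappa+2)-16\kappa(\kappa+5)B+96B^2.
\]
For $\kappa=128$ these become
\[
I(B)=4B(38-B)(3B-112),\qquad J(B)=14909440-272384B+96B^2.
\]
The function $J$ decreases on $[0,64]$, and $J(38)>0>J(56)$.

\smallskip
\emph{A supersolution.}
Let $\overline P:=P\exp(5200|z|^{1/200})$. It is $C^2$ in $\R^8$, its Hessian vanishes on the cone $\{|x'|=|x''|\}$, and $P\leq\overline P\leq CP$. Here $B=38+b$ with $b=26|z|^{1/200}$, and $zB'=b/200$. The bracket in \eqref{eq.sW} is at most $86b-304b\leq-200b$. If $B\geq56$, then $J<0$. If $B<56$, then $|z|<(18/26)^{200}<10^{-10}$, so $800\omega b>10^{10}>J$. Thus
\[
\s_2(D^2\overline P)\leq0\quad\text{in }\R^8.
\]

\emph{A subsolution.}
The function $G(M):=\tr M-|M|$ is superadditive, and $2\s_2(M)=G(M)(\tr M+|M|)$. Let $V:=r^5z^2\in C^2(\R^8)$ and $N:=-(1+r^2)^{-1/2}$. The matrix $(1+r^2)^{3/2}D^2N$ has seven eigenvalues equal to $1$ and one in $(-2,1]$. So
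\[
\Delta N\geq G(D^2N)\geq(1+r^2)^{-3/2}.
\]
Where $P>V$, we have $r^{123}z^{36}>1$. Formulas \eqref{eq.trW} and \eqref{eq.sW} with $\kappa=128$ and $B=38$ give
\[
\Delta P\geq r^{126}z^{36}\geq r^3,\qquad G(D^2P)\geq0.
\]
Where $P\leq V$, we have $z^2\leq\min\{1,r^{-6}\}$, and in particular $V\leq1$. The same formulas with $\kappa=5$ and $B=2$ give $\Delta V\geq8r^3$ and $\s_2(D^2V)\geq-Cr^6z^2$. Hence, on this set,
\[
G(D^2V)\geq-Cr^3z^2\geq-C(1+r^2)^{-3/2}.
\]
Fix a large $A_1$. Let $M$ be the Hessian of $P+A_1N$ where $P>V$, and that of $V+A_1N$ where $P\leq V$. Then $G(M)\geq(1+r^2)^{-3/2}$ and $\tr M\geq c(1+r^2)^{3/2}$. So $M\in\Gamma_2$ and $\s_2(M)\geq c/2$. Therefore, for large $A_2$, the function
\[
\underline u:=A_2\big(\max\{P,V\}+A_1N-1\big)
\]
is touched from below at every point by a $C^2$ function whose Hessian there lies in $\Gamma_2\cap\{\s_2>1\}$. Moreover $A_2P-C\leq\underline u\leq A_2P$.

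\smallskip
\emph{The solution.}
By \cite[Theorem 3]{CNS85}, there is a smooth $2$-convex solution $w_R$ of $\s_2(D^2w_R)=1$ in $B_R$ with $w_R=A_2P$ on $\partial B_R$. Neither $\underline u-w_R$ nor $w_R-A_2\overline P$ can have an interior maximum. Hence
\[
A_2P-C\leq w_R\leq A_2\overline P\leq CP\quad\text{in }B_R,
\]
with $C$ independent of $R$. By Lemma \ref{lem.LW}, a subsequence converges smoothly as $R\to\infty$. Adding a constant to the limit gives the required solution. For $n>8$, regard it as a function of $n$ variables. For \eqref{eq.quot}, use Remark \ref{rem.shift}.
\end{proof}

\section{Solutions of the $k$-Hessian equation with quadratic growth from below}\label{sec.k}

The following lemma says that $-d^\beta$ is $k$-convex for small $\beta>0$, where $d$ is the distance to the boundary of a $(k-1)$-convex domain. This is a statement of the type of Oka's lemma; compare \cite{HL13}. For $k=2$, an inequality of the same form with a better constant is contained in the proof of the compression inequality of Qiu--Yan \cite{QY26a}.

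\begin{lemma}\label{lem.Oka}
Let $\kappa\in\Gamma_{k-1}\subset\R^{n-1}$ with all $\kappa_i<1$, and put $\mu_i:=\kappa_i/(1-\kappa_i)$. Then $(\mu,1-\frac1{2n})\in\overline{\Gamma_k}$.
\end{lemma}

\begin{proof}
Since $\mu_i\geq\kappa_i$, we have $\mu\in\Gamma_{k-1}$. So it suffices to prove
\begin{equation}\label{eq.Oka}
\frac{k\,\s_k(\mu)}{\s_{k-1}(\mu)}\geq-2+\frac1n.
\end{equation}

Let $k=2$. Put $S:=\sum\mu_i$, and let $\mu_1$ be the largest entry. Then
\[
S=\sum\kappa_i+\sum\frac{\mu_i^2}{1+\mu_i}\geq\frac{|\mu|^2}{1+\mu_1}.
\]
Since $\sum_{i>1}(1+\mu_i)^{-1}\leq\sum_i(1-\kappa_i)\leq n-1$, the Cauchy--Schwarz inequality gives $\sum_{i>1}(1+\mu_i)\geq\frac{(n-2)^2}{n-1}$. That is, $\mu_1\leq S+\frac{n-2}{n-1}$. So $2\s_2(\mu)=S^2-|\mu|^2\geq-(2-\frac1n)S$.

For general $k$, let $p(s):=\prod_i(1+s\kappa_i)$. For $-1\leq s\leq0$,
\[
p^{(j)}(s)=j!\,p(s)\,\s_j\Big(\frac{\kappa_1}{1+s\kappa_1},\dots,\frac{\kappa_{n-1}}{1+s\kappa_{n-1}}\Big),
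\]
and this is positive for $j\leq k-1$. The polynomial $p^{(k-2)}$ has only real roots. So it is a positive multiple of $\prod_{i=1}^{n-1}(1+s\tilde\kappa_i)$, with $\tilde\kappa_i<1$ and $\sum\tilde\kappa_i>0$. The left side of \eqref{eq.Oka} equals $p^{(k)}(-1)/p^{(k-1)}(-1)$. This is the left side of \eqref{eq.Oka} for $\tilde\kappa$ and $k=2$, which we have already estimated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.k}]
Assume $u(0)=0$, and let $u_R(x):=R^{-2}u(Rx)$ with $R\geq1$. Choose a regular value $h\in[1,2]$ of $u_R$. The set $\Omega:=\{u_R<h\}$ lies in a ball $B_L$, with $L$ independent of $R$. The principal curvatures of $\partial\Omega$ belong to $\Gamma_{k-1}$, because the restriction of a matrix in $\Gamma_k$ to a hyperplane is in $\Gamma_{k-1}$. Put $d:=\dist(\cdot,\partial\Omega)$, $\beta:=\frac1{4n}$, and
\[
\Psi:=u_R-h+\Lambda d^\beta+\frac{L^2-|x|^2}{2L^2}.
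\]
We claim that $\Psi\geq0$ in $\Omega$ if $\Lambda=\Lambda(n,k,L)$ is large.

Otherwise $\Psi$ has an interior minimum point $x_0$. Let $z\in\partial\Omega$ be nearest to $x_0$. Take a small piece of a quadric tangent to $\partial\Omega$ at $z$, whose principal curvatures are slightly smaller and still in $\Gamma_{k-1}$. It lies outside $\Omega$. The distance $\tilde d$ to it is smooth near $x_0$ and touches $d$ from above there. At $x_0$, in principal coordinates,
\[
D^2(-\tilde d^{\,\beta})=\beta d^{\beta-2}\operatorname{diag}(\mu,1-\beta).
\]
Here $\mu$ is as in Lemma \ref{lem.Oka}, with $\kappa$ equal to $d(x_0)$ times the curvatures of the quadric. Since $1-\beta=(1-\frac1{2n})+\beta$, minimality gives
\[
D^2u_R(x_0)\geq M+\Lambda\beta^2d^{\beta-2}e_n\otimes e_n+L^{-2}I\qquad\text{with }M\in\overline{\Gamma_k}.
\]
Thus $1\geq\Lambda\beta^2L^{\beta-2}L^{-2(k-1)}$, which is false for large $\Lambda$.

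From $\Psi(0)\geq0$ we get $\Lambda d(0)^\beta\geq1/2$. So $u\leq2R^2$ in $B_{c'R}$, with $c'>0$ independent of $R$. Hence $u$ has quadratic growth from above as well as from below. By \cite{WB22}, an entire $k$-convex solution of $\s_k(D^2u)=1$ with this two-sided growth is a quadratic polynomial.
\end{proof}

\end{document}
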